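\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\med}{\operatorname{median}}

\begin{document}

\title[Local statistics of the 6V and 20V models]{Local statistics inside the arctic curve of the uniform 6V and 20V models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the uniformly weighted Six and Twenty Vertex models on an arbitrary domain with fixed boundary conditions. We prove that near every point where the limit shape has a non-frozen tangent plane, the model converges to the pure phase with the slope of that plane. This gives in particular the bulk local limit of large Alternating Sign Matrices. The proof controls the slope down to the lattice scale, and then obtains translation invariance from an exact identity for tower moves. It uses no determinantal structure.
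\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Six Vertex (6V) model and its triangular lattice relative, the Twenty Vertex (20V) model, describe lattice paths that cannot cross but interact when they touch. Under fixed boundary conditions a large domain splits into frozen regions and a liquid one, separated by an arctic curve. For the 6V model with domain wall boundary conditions this curve was predicted in \cite{CP,CS}. The prediction was proved in \cite{Agg1} for uniform weights, that is for Alternating Sign Matrices (ASM). For the 20V model, arctic curves were obtained by the Tangent Method on a square \cite{DDG}, and by Di Francesco on a triangle \cite{DF}.

These phase diagrams locate the liquid phase without describing it. The expected description was formulated for domino tilings by Cohn, Kenyon and Propp \cite{CKP}: near a point of the liquid region, one should see the translation invariant pure phase whose slope is the gradient of the limit shape at that point. The rest of the boundary condition should be forgotten. Aggarwal \cite{Agg2} proved this for lozenge tilings of arbitrary domains, using the explicit surface tension and a comparison with a determinantal process. He also obtained the local statistics of the stochastic 6V model \cite{Agg3}, a Markov process in the ferroelectric regime.

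Much is now known on the uniform ice models, which are not free fermionic. Their pure phases were classified by Sheffield \cite{She}, and their limit shapes obey a variational principle \cite{She,LT}. The limit shape of ASM was computed by Bufetov and Obukhov \cite{BO}, and the fluctuations of their arctic curve were found in \cite{Li,Liao}. At zero slope the height has logarithmic variance \cite{DHLRR,DGPS}, and Gaussian free field limits for the 6V model are given in \cite{DKLM,OAI}, the second of which includes uniform weights. As to local statistics, the large deviation principles of \cite{She,LT} determine their \emph{average} over a macroscopic region. Such an average ignores any set of positions of density zero. To our knowledge, the local limit at a prescribed position of the liquid region was not known, even for ASM.

In the present paper we prove the Cohn--Kenyon--Propp prediction for the uniform 6V and 20V models, on arbitrary domains. If the limit shape is differentiable at a point $x_0$, with a non-frozen gradient $s$, then the configuration seen from \emph{any} sequence of lattice positions tending to $x_0$ converges to the pure phase of slope $s$ (Theorem \ref{shapethm}). This follows from a statement in finite size (Theorem \ref{mainthm}): boundary values that are macroscopically close to a plane produce the pure phase at the centre, whatever their microscopic form.

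The division of the proof into a control of the local slope and a coupling follows \cite{Agg2}, but both parts need other tools. For the first, we show that a very weak quantitative concavity of the entropy is enough. For the second, we observe that the tower moves of Luby, Randall and Sinclair \cite{LRS}, and a version of them for the 20V model, can replace the continuous symmetry in the argument of Mermin and Wagner \cite{MW}.

The paper is organized as follows. Sect.~\ref{defsec} defines the models and three transformations of their configurations. In Sect.~\ref{enumsec} we count configurations with a given profile, with polynomial error terms, and bound the modulus of concavity of the entropy. Sect.~\ref{asymsec} contains the main results: Theorem \ref{slopethm} on the local slope, and Theorems \ref{mainthm} and \ref{shapethm} on the local statistics. Sect.~\ref{exsec} applies them to ASM, to the triangle of \cite{DF} and to infinite volume Gibbs measures. Sect.~\ref{discsec} lists what remains open.

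\section{Definition of the models}\label{defsec}

\subsection{Ice rule and height functions}

A configuration of the 6V (resp.\ 20V) model is an orientation of the edges of the square (resp.\ triangular) lattice, with as many incoming as outgoing edges at each vertex. Let $\G$ be the dual lattice. It is square (resp.\ honeycomb), of degree $q=4$ (resp.\ $q=3$). It is bipartite, and we place an even vertex at the origin.

A \emph{height function} is a map $h:\G\to\Z$, even on even vertices, with $|h(x)-h(y)|=1$ for neighbours $x\sim y$. Configurations correspond to height functions modulo even constants: the height increases when one crosses an arrow pointing to the left. A \emph{pattern} is the restriction of a height function to a set of vertices.

Let $\Lambda$ be the lattice of translations preserving the even vertices. We choose linear coordinates in which $\Lambda=\Z^2$. With $d$ the graph distance, the polygon of allowed slopes and the associated norm are
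$$\cN=\{s:\ s\cdot v\le d(0,v)\ \text{for all } v\in\Lambda\},\qquad \|v\|=\max_{s\in\cN}s\cdot v .$$
We have $d(x,y)=\|y-x\|+O(1)$. We denote the interior of $\cN$ by $\cN^\circ$, and call the slopes of $\partial\cN$ \emph{frozen}.

We write $Q_r(z)=z+[-r,r]^2$, $Q_r=Q_r(0)$ and $\square_n=[0,n)^2$. A region also stands for the set of vertices it contains. For $D\subset\G$, $\partial^*D$ is the set of vertices outside $D$ with a neighbour in $D$. The letters $c,C$ denote positive constants, which may change from line to line.

\subsection{Boundary conditions and pure phases}

For a finite set $D$ and a height function $\psi$, let $\PP_{D,\psi}$ be the uniform measure on height functions equal to $\psi$ outside $D$. Let $Z_{D,\psi}$ be their number and $H_{D,\psi}$ their mean.

A \emph{Gibbs measure} is a law on height functions modulo even constants such that, for each finite $D$, the conditional law given $h$ outside $D$ is $\PP_{D,h}$. A $\Lambda$-invariant Gibbs measure has slope $s$ if $\E(h(v)-h(0))=s\cdot v$ for $v\in\Lambda$.

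\begin{thm}[{\cite[Chapters 3, 6, 9]{She}}]\label{shethm}
Every $\Lambda$-invariant Gibbs measure is a mixture of ergodic ones. For each $s\in\cN^\circ$ there is exactly one ergodic Gibbs measure $\mu_s$ of slope $s$.
\end{thm}

We call $\mu_s$ the \emph{pure phase} of slope $s$. To match the setting of \cite{She}, put $k=\lfloor h/2\rfloor$. The constraint becomes
\begin{equation}\label{kform}
k(x)-k(y)\in\{0,1\}\qquad (x\sim y,\ x \text{ even}),
\end{equation}
which is a periodic Lipschitz simply attractive potential. The honeycomb lattice is viewed as a brick wall in the square lattice, with the redundant constraint $|h(x)-h(y)|\le3$ on the missing edges.

We also use periodic boundary conditions. For $s\in\cN^\circ$ with $ns\in2\Z^2$, let $\cT_n(s)$ be the set of height functions with $h(0)=0$ and $h(x+nv)=h(x)+ns\cdot v$ for all $v\in\Lambda$. For general $s$, we denote by $s^{(n)}$ a nearest point of $\frac2n\Z^2$.

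Height functions are stable under $\max$ and $\min$, so these measures are stochastically increasing in the prescribed heights. Revealing the heights along a path and applying Azuma's inequality gives the standard bounds of \cite{CEP}:
\begin{align}
\PP_{D,\psi}\big(|h(x)-H_{D,\psi}(x)|\ge a\big)&\le 2e^{-a^2/8d(x,D^c)},\label{conc}\\
\PP_{\cT_n(s)}\big(|h(x)-h(z)-s\cdot(x-z)|\ge a+C\big)&\le 2e^{-a^2/8d(x,z)}\quad(z\in\Lambda).\label{conct}
\end{align}
In the second line, the mean is given by translation invariance of the increments.

\subsection{Transformations of height functions}

We use three operations: gluing, averaging and tower moves.

\begin{lemma}\label{gluelem}
Let $0<\eta\le1$, $b\ge1$, and let $u$ be Lipschitz on $\R^2$ with $\nabla u\in(1-\eta)\cN$. Suppose that patterns within $b$ of $u$ are given on sets at mutual distance at least $Cb/\eta$. Then they extend to a single height function within $b+C$ of $u$. Periodic data also have a periodic extension.
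\end{lemma}

\begin{proof}
The union $f$ of the patterns is $1$-Lipschitz for $d$. Hence $x\mapsto\min_y(f(y)+d(x,y))$ is a height function extending it, and is periodic if the data are. The same formula, applied to $u$ rounded to the right parity, gives a height function within $C$ of $u$. Truncating the extension between two vertical shifts of this function brings it within $b+C$ of $u$.
\end{proof}

Let $S(Q,u,b)$ be the logarithm of the number of patterns on $Q$ that are within $b$ of the function $u$.

\begin{lemma}\label{avlem}
If $u$ is the average of $u_1,\dots,u_{2^j}$, then
$$2^{-j}\sum_i S(Q,u_i,b)\le S(Q,u,b+j).$$
\end{lemma}

\begin{proof}
The discrete Brunn--Minkowski inequality of \cite{KL,HKS} states that finite sets $A,B\subset\Z^N$ satisfy
$$|A|\,|B|\le\big|\{\lfloor\tfrac{k+k'}2\rfloor:k\in A,k'\in B\}\big|\ \big|\{\lceil\tfrac{k+k'}2\rceil:k\in A,k'\in B\}\big| ,$$
with coordinatewise rounding. Both rounded midpoints preserve \eqref{kform}, and give height functions within $1$ of $(h+h')/2$. This is the case $j=1$, and we iterate.
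\end{proof}

A \emph{tower} is a directed self-avoiding path $T=(x_1,\dots,x_k)$ in $\G$, with $k\ge1$. Given $h$, we say that $T$ is
\begin{itemize}
\item \emph{raisable} if $x_{i+1}$ is the only lower neighbour of $x_i$ for $i<k$, and $x_k$ has no lower neighbour;
\item \emph{lowerable} if $x_{i-1}$ is the only higher neighbour of $x_i$ for $i>1$, and $x_1$ has no higher neighbour.
\end{itemize}
In both cases $h$ decreases along $T$. The map $h\mapsto h+2\cdot\one_T$ is a bijection from the height functions for which $T$ is raisable to those for which it is lowerable. At most one raisable tower starts at a given vertex, and at most one lowerable tower ends there. We give $T$ the weight $\kappa_T=q/(q-2)$ if $k=1$, and $\kappa_T=1$ otherwise.

\begin{lemma}\label{towerlem}
There is a function $J_h(x,y)=-J_h(y,x)$ on edges, depending only on the heights at $x$, $y$ and their neighbours, such that
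\begin{equation}\label{towerid}
\sum_{T\ {\rm starts\ at}\ x}\kappa_T\one_{T\ {\rm raisable}}-\sum_{T\ {\rm ends\ at}\ x}\kappa_T\one_{T\ {\rm lowerable}}=\sum_{y\sim x}J_h(x,y)
\end{equation}
whenever no infinite monotone path starts at $x$.
\end{lemma}

\begin{proof}
Let $q=4$, and suppose that $x$ has exactly one lower neighbour $y$. The two neighbours of $x$ off the line $xy$ are higher than $x$. This forces the two neighbours of $y$ off this line to be higher than $y$, and so on along the line. The descent from $x$ therefore never branches, and it is a raisable tower. The same holds for ascents. When $x$ has $0,1,2,3,4$ lower neighbours, the left side of \eqref{towerid} is thus $2,1,0,-1,-2$. We take $J_h(x,y)=(h(y)-h(x))/2$.

Let $q=3$. Suppose that $x_{i+1}$ and $x_{i+2}$ are the only lower neighbours of $x_i$ and $x_{i+1}$ respectively. Complete them to a hexagon $x_ix_{i+1}x_{i+2}yy'y''$. Then $h(y'')=h(x_i)+1=h(x_{i+2})+3$, so $y$ is higher than $x_{i+2}$. Hence $x_{i+2}$ has at most one lower neighbour.

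It follows that if $x$ has exactly one lower neighbour $y$, then a raisable tower starts at $x$ unless $x$ is the only higher neighbour of $y$. In that case we call the ordered pair $(x,y)$ blocked. By symmetry, if $y$ has exactly one higher neighbour $x$, then a lowerable tower ends at $y$ unless $(x,y)$ is blocked. Local minima and maxima contribute $3$ and $-3$. So \eqref{towerid} holds with
\[J_h(x,y)=h(y)-h(x)-\one_{(x,y)\ {\rm blocked}}+\one_{(y,x)\ {\rm blocked}}.\qedhere\]
\end{proof}

For $q=4$ these towers are those of \cite{LRS}. A telescoping sum of the same kind underlies the stationarity of the dimer growth process of \cite{Ton}.

\section{Enumerative results}\label{enumsec}

This section gives quantitative forms of the variational principle of \cite{CKP,She} and of the strict convexity theorem of \cite{She}. We often use that forgetting the heights in a boundary layer of $N$ vertices divides the number of patterns by at most $C^N$.

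\subsection{Planar profiles}

\begin{prop}\label{entprop}
The limit $\ent(s)=\lim_n n^{-2}\log|\cT_n(s^{(n)})|$ exists on $\cN^\circ$. It is nonnegative, bounded and concave. For $n\ge C$, $s\in(1-\eta)\cN$, $a\in\R$ and $b\ge n^{2/3}$,
\begin{equation}\label{planar}
\big|S(\square_n,a+s\cdot x,b)-n^2\ent(s)\big|\le Cnb/\eta .
\end{equation}
\end{prop}

\begin{proof}
Put $t_n=\log|\cT_n(s^{(n)})|\in[0,Cn^2]$. We may assume $b\le c\eta n$, as \eqref{planar} is otherwise trivial.

By \eqref{conct}, at least half of the elements of $\cT_n(s^{(n)})$, after a fixed vertical shift, are within $b$ of $a+s\cdot x$ on $\square_n$. Conversely, take a pattern within $b$ of this plane, erase a margin of width $Cb/\eta$, repeat it periodically and apply Lemma \ref{gluelem}. These two maps show that
\begin{equation}\label{torusbox}
S(\square_n,a+s\cdot x,b)=t_n+O(nb/\eta).
\end{equation}
Gluing patterns on the translates of $\square_n$ inside $\square_m$ now gives
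$$\liminf_{m\to\infty}t_m/m^2\ge t_n/n^2-Cn^{-1/3}/\eta .$$
So the limit exists and obeys this lower bound. Restricting a pattern on $\square_{2n}$ to the four quarters gives $t_{2n}\le4t_n+Cn^{5/3}/\eta$. By iteration, $\ent(s)\le t_n/n^2+Cn^{-1/3}/\eta$. This proves \eqref{planar}. Lemma \ref{avlem} then shows that $\ent$ is midpoint concave. Being bounded, it is concave.
\end{proof}

\subsection{Change of boundary conditions}

The next estimate holds even for frozen boundary values.

\begin{lemma}\label{bdrylem}
Let $2\le\Delta\le R$. The height functions within $\Delta$ of $\psi$ on $\partial^*Q_R$ have at most $Z_{Q_R,\psi}\exp(CR^{3/2}\Delta^{1/2}\log R)$ distinct restrictions to $Q_R$.
\end{lemma}

\begin{proof}
Let $h_-(x)=\max_z(\psi(z)-d(x,z))$ and $h_+(x)=\min_z(\psi(z)+d(x,z))$, with $z\in\partial^*Q_R$. Given $h$, the height function $h'=\med(h_-,h,h_+)$ equals $\psi$ on $\partial^*Q_R$. We bound the information needed to recover $h$ from $h'$ on $Q_R$.

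If $h(x)\ne h'(x)$, then $|h(x)-h(z)|>d(x,z)-\Delta$ for some $z\in\partial^*Q_R$. Along any geodesic from $x$ to $z$, all but at most $\Delta$ increments of $h$ then have the same sign. Call \emph{lines} the straight lines of the square lattice and the zigzag lines of the honeycomb lattice. Some geodesic from $x$ to $z$ begins with $d(x,z)/2-1$ or more steps along a line.

Put $\lambda=\lceil\sqrt{R\Delta}\rceil$. Outside a boundary layer of $CR\lambda$ vertices, the set $\{h\neq h'\}$ is therefore covered by line segments of length $\lambda$, each with at most $\Delta$ exceptional increments. There are $O(R)$ lines to consider. On each of them, a minimal subcover has $O(R/\lambda)$ segments. A segment and its heights are described by $C\Delta\log R$ bits. The total is $C(R\lambda+R^2\lambda^{-1}\Delta\log R)$ bits.
\end{proof}

\subsection{General profiles}

For a Lipschitz function $f$ with $\nabla f\in\cN^\circ$, write $I(f)=\int_{Q_R}\ent(\nabla f)$.

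\begin{prop}\label{varprop}
For $R\ge C$ and every $\psi$, there is a continuous piecewise affine function $u$ with $\nabla u\in\cN^\circ$ such that $|u-H_{Q_R,\psi}|\le R^{1-1/50}$ on $Q_R$, and
$$I(v)\le I(u)+R^{2-1/50}$$
for every Lipschitz $v$ with $\nabla v\in\cN^\circ$ that equals $u$ near $\partial Q_R$.
\end{prop}

\begin{proof}
Normalize $\psi(0)=0$, and write $H=H_{Q_R,\psi}$, $Z=Z_{Q_R,\psi}$. Put $b=R^{0.6}$. Let $n$, $m$, $1/\eta$ be powers of $2$ within a factor $2$ of $R^{0.7}$, $R^{0.8}$, $R^{0.05}$ respectively. For $f$ on $\R^2$ with $\nabla f\in\cN$, set
$$\bar f(x)=\frac{1-\eta}{m^2}\int_{[0,m]^2}f(x+y)\,dy .$$
Its gradient lies in $(1-\eta)\cN$ and is $C/m$-Lipschitz.

Tile $Q_R$ by translates of $\square_n$, up to a layer of area $CRn$. On each tile, $\bar f$ is within $Cn^2/m\le Cb$ of a tangent plane. Also $\ent(\nabla\bar f)$ varies there by at most $Cn/(m\eta)$, since a bounded concave function is $C/\eta$-Lipschitz on $(1-\eta)\cN$. We may restrict patterns to the tiles, or glue patterns of the tiles after erasing margins. By \eqref{planar} this gives
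\begin{equation}\label{smooth}
S(Q_R,\bar f,2b)-CR^{1.95}\le I(\bar f)\le S(Q_R,\bar f,Cb)+CR^{1.95}.
\end{equation}

The function $U(x)=\inf_{y\in\G}(H(y)+\|x-y\|)$ has gradient in $\cN$ and is within $C$ of $H$. By \eqref{conc}, at least $Z/2$ of our height functions are within $b$ of $U$. Hence
$$S(Q_R,U(\cdot+y),b)\ge\log Z-CRm\qquad(y\in\Lambda\cap\square_m).$$
Apply Lemma \ref{avlem} to $1/\eta-1$ copies of each of these translates, together with $m^2$ copies of the zero function, for which $S\geq0$. Their average is within $C$ of $\bar U$. So \eqref{smooth} gives
$$\log Z\le I(\bar U)+CR^{1.95}.$$
Let $u$ interpolate $\bar U$ linearly on the standard triangulation of $\Z^2$. Then $|\nabla u-\nabla\bar U|\le C/m$, so the last bound also holds for $u$. Moreover $|u-H|\le CR^{0.95}$ on $Q_R$.

Now extend $v$ by $u$ outside $Q_R$. By concavity, $I(v)\le I(\bar v)+CR^{1.95}$. Since $\bar v$ is within $CR^{0.95}$ of $\psi$ on $\partial^*Q_R$, \eqref{smooth} and Lemma \ref{bdrylem} give $I(\bar v)\le\log Z+CR^{1.975}\log R$. The Proposition follows.
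\end{proof}

\subsection{Strict concavity}

\begin{prop}\label{strictprop}
Let $K\subset\cN^\circ$ be compact, and let $\delta>0$ be small enough in terms of $K$. If $p\in K$, $p'\in\cN^\circ$ and $|p-p'|\ge\delta$, then
$$\ent\Big(\frac{p+p'}2\Big)\ge\frac{\ent(p)+\ent(p')}2+\omega(\delta),\qquad \omega(\delta)=\exp(-\delta^{-25}).$$
\end{prop}

As in \cite{She}, the proof combines cluster swapping with the argument of Burton and Keane \cite{BK}. We fold a pair of surfaces of slopes $p,p'$ into a pair of slope $\bar p=(p+p')/2$, and show that the result is atypical.

\begin{proof}
Constants may depend on $K$. The concavity gap is nondecreasing as $p'$ moves away from $p$ along a ray, so we may take $|p-p'|=\delta$. By continuity it is enough to treat rational $p,p'$ with $\delta/2\le|p-p'|\le2\delta$. They lie in $(1-\eta)\cN$ for a fixed $\eta>0$.

Put $L=\lceil\delta^{-12}\rceil$ and $A=\delta^{-10}$. Let $M$ be a multiple of $6L$, to be chosen in Step 1. Let $n$ be a large multiple of $M$ with $np,np'\in2\Z^2$. Divide $V=\square_n$ into \emph{blocks} of side $M$, and each block into squares of side $6L$, whose centres we call \emph{sites}. Shrink the blocks by a bounded amount so that no edge joins two of them.

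\smallskip
\emph{Step 1: forks are rare.} A site $z$ of a block $B$ is a \emph{fork} for a pair of height functions $(h',g')$ if:
\begin{enumerate}
\item on $Q_{2L}(z)$, both $h'$ and $g'$ are within $A$ of $g'(z)+\bar p\cdot(x-z)$;
\item at least three components of $\{h'>g'\}\cap(B\cup\partial^*B)$ meet both $Q_A(z)$ and $\partial^*B$.
\end{enumerate}
It is a \emph{trifurcation} if $\{h'>g'\}\cap Q_L(z)$ contains a connected set whose removal from $\{h'>g'\}\cap(B\cup\partial^*B)$ leaves at least three components that are adjacent to this set and meet $\partial^*B$.

A block has at most $|\partial^*B|\le CM$ trifurcations. Indeed, contract the connected sets to points, take a spanning forest, and prune it until all its leaves are in $\partial^*B$. Each contracted point then has degree at least $3$.

Given a fork $z$, consider the height function $\Gamma(x)=g'(z)+A'-d(x,z)$. Here $A'\le CA$ is an even integer, large enough that $\Gamma>g'$ on $Q_A(z)$. The sets $\{\Gamma>g'\}$ and $\{\Gamma>h'\}$ contain every geodesic from one of their points to $z$. By (1), and since $A/L$ is small, they avoid $Q_{2L}(z)\setminus Q_L(z)$. So they are connected subsets of $Q_L(z)$. Set
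$$h''=\max\big(h',\min(g'+2,\Gamma)\big).$$
Then $h''=h'$ outside $Q_L(z)$, and $\{h''>g'\}=\{h'>g'\}\cup\{\Gamma>g'\}$. Thus $z$ is a trifurcation for $(h'',g')$. This modification is at most $e^{CL^2}$-to-one.

For a uniform pair with arbitrary values outside $B$, the expected number of forks in $B$ is therefore at most $e^{CL^2}M$. Call $B$ \emph{crowded} if at least half of its $(M/6L)^2$ sites are forks. We can choose $M\le e^{CL^2}$ so that this has probability at most $1/100$. The blocks are conditionally independent given the heights between them. Hence, for a uniform pair with arbitrary values outside $V$,
\begin{equation}\label{crowded}
\PP(\text{at least half of the blocks are crowded})\le5^{-(n/M)^2}.
\end{equation}

\smallskip
\emph{Step 2: folding.} Given height functions $h,g$, let $\varphi=(h-g)/2$. Let $\chi(x)$ be the maximum, over paths from $x$ to $V^c$, of the minimum of $\varphi$ on the path. Then $\chi\le\varphi$, with equality outside $V$. For neighbours, $\chi(x)\ge\min(\varphi(x),\chi(y))$. It follows that $\chi$ is $1$-Lipschitz, and that
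\begin{equation}\label{jump}
x\sim y,\ \chi(x)\ne\chi(y)\quad\Longrightarrow\quad\varphi(x)=\chi(x),\ \varphi(y)=\chi(y).
\end{equation}
Let $F(k)=\dist(k,20\Z)$ and $\sigma_k=F(k)-F(k-1)=\pm1$. Define
$$\varphi'=F(\chi)+\sigma_\chi\,(\varphi-\chi),\qquad h'=\frac{h+g}2+\varphi',\qquad g'=\frac{h+g}2-\varphi' .$$
By \eqref{jump}, $\varphi'$ and $\varphi$ have the same increment up to sign on each edge. They also have the same parity. So $h'$ and $g'$ are height functions. Their values on $\partial^*V$ are determined by those of $h,g$ there.

For fixed values of $h,g$ on $\partial^*V$, this map is injective on $V$. To see this, define $\varphi^{(k)}$ as $\varphi'$, with $\min(\chi,k)$ in place of $\chi$. On $V\cup\partial^*V$, it equals $\varphi'$ for large $k$, and it is an invertible affine function of $\varphi$ for very negative $k$. One passes from $\varphi^{(k+1)}$ to $\varphi^{(k)}$ by multiplying $\varphi^{(k+1)}-F(k)$ by $\sigma_k\sigma_{k+1}$ on $\{\chi>k\}$. By \eqref{jump}, this set is the union of the components of $\{\varphi^{(k+1)}\ne F(k)\}$ that meet $\partial^*V\cap\{\varphi>k\}$. So $\varphi^{(k+1)}$ determines $\varphi^{(k)}$, and $\varphi'$ determines $\varphi$.

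\smallskip
\emph{Step 3: folding creates forks.} Take $(h,g)$ uniform in $\cT_n(p)\times\cT_n(p')$. Call a site $z$ \emph{regular} if
$$|h(x)-h(z)-p\cdot(x-z)|\le(L+|x-z|)^{2/3}\qquad\text{for all }x\in\G,$$
and likewise for $g$ and $p'$. By \eqref{conct}, this has probability at least $7/8$ for small $\delta$. We claim that a regular site is a fork for the folded pair.

Start in $Q_{2L}(z)$, and follow a lattice path along the direction $p-p'$ for a distance $t$. Then $\varphi$ increases by at least $c\delta t-C(L+t)^{2/3}\ge-CL^{2/3}$. Hence $0\le\varphi-\chi\le CL^{2/3}$ on $Q_{2L}(z)$. As $L^{2/3}/A$ is small, (1) follows.

Next fix $k\equiv10\pmod{20}$ with $|k-\varphi(z)|\le50$. Take a doubly infinite lattice path following the line through $z$ in the direction $p-p'$. At distance more than $A/2$ from $z$, its forward part has $\varphi>k$, and hence $\chi>k$. Its backward part has $\chi\le\varphi<k$. So it crosses the edge boundary of $\{\chi\ge k\}$ an odd number of times, all within $Q_A(z)$.

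This edge boundary is a subgraph of the dual of $\G$ with even degrees. Each of its finite components is crossed an even number of times, so some infinite component is crossed. We obtain an infinite chain of adjacent faces, starting in $Q_A(z)$. By \eqref{jump}, each of them has a vertex with $\varphi=\chi=k$. On all vertices of these faces, $\varphi$ and $\chi$ are then within $3$ of $k$, so $\varphi'\ge7-6>0$.

Three consecutive choices of $k$ give three infinite connected subsets of $\{h'>g'\}$. A path joining two of them has an edge on which $\chi$ takes the values $j$ and $j+1$, with $j\in20\Z$. By \eqref{jump}, $\varphi'$ vanishes at one end of that edge. So the three sets lie in different components, which proves (2).

\smallskip
\emph{Step 4: counting.} With probability at least $1/2$, three quarters of the sites are regular. In that case at least half of the blocks are crowded for $(h',g')$, and $h',g'$ are within $Cn^{2/3}$ of $\bar p\cdot x$ on $\partial^*V$. By Lemma \ref{gluelem}, such boundary values occur, up to a constant, in $\cT_{n'}(\bar p^{(n')})$ for some $n'\le n+Cn^{2/3}$. So they have at most $\exp(n^2\ent(\bar p)+o(n^2))$ extensions to $V$.

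There are $e^{O(n)}$ possible values of $(h,g)$ on $\partial^*V$. By injectivity and \eqref{crowded},
$$\tfrac12|\cT_n(p)|\,|\cT_n(p')|\le5^{-(n/M)^2}\exp\big(2n^2\ent(\bar p)+o(n^2)\big).$$
Letting $n\to\infty$, the concavity gap is at least $1/(2M^2)\ge\exp(-C\delta^{-24})\ge\omega(\delta)$.
\end{proof}

\section{Asymptotic results: local statistics}\label{asymsec}

\subsection{The method}

From now on $s\in\cN^\circ$ is fixed, and constants may depend on it. We say that $\psi$ is \emph{$\varepsilon$-planar} around $Q_R$ if, for some constant $a$,
$$|\psi(x)-a-s\cdot x|\le\varepsilon R\qquad(x\in\partial^*Q_R).$$
We first show that such boundary values impose a slope close to $s$ at all small scales, around any given point. Towers are then short, and Lemma \ref{towerlem} forces the height to fluctuate. These fluctuations let us couple the model with a translate of itself. Local limits are thus translation invariant, and Theorem \ref{shethm} identifies them.

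A function $f$ is \emph{$(\rho,\ell)$-flat} on $Q$ if
$$|f(y)-f(x)-s\cdot(y-x)|\le\rho\,|y-x|_1+\ell\qquad(x,y\in Q).$$
Let $K_\rho=s+[-\rho,\rho]^2$, and fix $\rho_0>0$ with $K_{2\rho_0}\subset\cN^\circ$.

\subsection{Rearrangement and improvement of flatness}

Here $|A|$ is the area of $A\subset\R^2$, and $A^\lambda$ is its $\lambda$-neighbourhood. The first lemma is a local form of the classical monotone rearrangement (see \cite{Kaw}).

\begin{lemma}\label{rearlem}
Let $u$ be continuous and piecewise affine on $Q_a$, with $\nabla u\in\cN^\circ$. Let $e$ be one of the four unit coordinate vectors, and $0<\delta<1$. Assume that $\partial_eu\ne k$ on every piece, and that $u(x+te)-u(x)>kt$ whenever $t\ge\lambda$. Then there are a continuous piecewise affine $u^*$ on $Q_{a-3\lambda}$ and a set $E$ such that:
\begin{enumerate}
\item $\partial_eu^*>k$, and $\nabla u^*$ lies in the convex hull of the values of $\nabla u$;
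\item $|u^*-u|\le C\lambda$, and $u^*=u$ outside $E$;
\item $|E\cap A|\le C\delta^{-1}|\{\partial_eu<k+\delta\}\cap A^\lambda|$ for measurable $A\subset Q_{a-3\lambda}$;
\item for $t\le a-3\lambda$,
$$\int_{Q_t}\ent(\nabla u^*)\ge\int_{Q_t}\ent(\nabla u)-C|E\cap(\partial Q_t)^\lambda| .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Use coordinates $(x,y)$ with $e=(1,0)$, and put $f=u-kx$. For $f(-a,y)<z<f(a,y)$, the solutions of $f(x,y)=z$ lie in an interval of length less than $\lambda$. For almost all $(y,z)$ they are simple roots $x_1<\dots<x_{2j+1}$, at which $f_x$ has signs $+,-,\dots,+$. The function
$$X(y,z)=-a+\text{length of }\{x:f(x,y)<z\}=x_1-x_2+\dots+x_{2j+1}$$
is continuous and piecewise affine. It lies between the extreme roots, and
$$X_z=\sum_i\frac1{|f_x(x_i,y)|}>0,\qquad X_y=-\sum_i\frac{f_y(x_i,y)}{|f_x(x_i,y)|}.$$
Define $f^*$ by $f^*(X(y,z),y)=z$, and put $u^*=f^*+kx$. Implicit differentiation gives
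\begin{equation}\label{bary}
\nabla u^*(X,y)=\sum_i\theta_i\nabla u(x_i,y),\qquad\theta_i=\frac1{X_z\,|f_x(x_i,y)|},\qquad\sum_i\theta_i=1 .
\end{equation}
This proves (1).

Let $E$ be the set of points $(x,y)$ such that $f(\cdot,y)$ takes the value $f(x,y)$ more than once. The map $\Phi(x,y)=(X(y,f(x,y)),y)$ moves points by less than $\lambda$, is the identity outside $E$, and satisfies $f^*\circ\Phi=f$. This gives (2).

The inverse branches of $\Phi$ have Jacobians of absolute value $\theta_i$. By \eqref{bary} and concavity, $\int_{Q_t}\ent(\nabla u^*)\ge\int_{\Phi^{-1}(Q_t)}\ent(\nabla u)$. Since $Q_t\setminus\Phi^{-1}(Q_t)\subset E\cap(\partial Q_t)^\lambda$, we get (4).

Finally, a level with several roots has at most twice as many ascending as descending ones. The area formula on each line gives $\int_{E\cap A}(f_x)_+\le2\int_{A^\lambda}(f_x)_-$. Hence $\delta\,|E\cap A\cap\{f_x\ge\delta\}|\le C|\{f_x<0\}\cap A^\lambda|$, and (3) follows.
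\end{proof}

We now run an iteration of De Giorgi type. Put $\delta(\ell)=(\log1/\ell)^{-1/30}$, so that $\omega(\delta(\ell))=\ell^{o(1)}$ as $\ell\to0$.

\begin{lemma}\label{flatlem}
Let $\ell$ be small enough and $0\le\rho\le\rho_0$. Let $u$ be continuous, piecewise affine and $(\rho,\ell)$-flat on $Q_1$, with $\nabla u\in\cN^\circ$. Assume that
$$\int_{Q_1}\ent(\nabla v)\le\int_{Q_1}\ent(\nabla u)+\ell^{10}$$
for every Lipschitz $v$ with $\nabla v\in\cN^\circ$ that equals $u$ near $\partial Q_1$. Then $u$ is $(\rho+48\delta(\ell),\ell^3)$-flat on $Q_{1/2}$.
\end{lemma}

\begin{proof}
Write $\delta=\delta(\ell)$, $\lambda=\ell^{3/4}$ and $B(r)=\{\nabla u\notin K_r\}$. Fix $r\in[\rho,\rho+45\delta]$.

Apply Lemma \ref{rearlem} successively in the four directions $e$, each time with a generic $k\in(s\cdot e-r-2\delta,\,s\cdot e-r-\delta)$. By flatness, the first application may use the length $\ell/\delta$. By (2), each later one may use $C/\delta$ times the previous length. All four lengths are thus at most $C\ell\delta^{-4}$, which is $o(\lambda)$.

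Let $u^*$ be the final function, and $E$ the union of the four exceptional sets. By (1), each step preserves the earlier constraints, so $\nabla u^*\in K_{r+2\delta}$. At each step, the gradient lies in $K_r$ almost everywhere outside $B(r)$ and the earlier exceptional sets. So (3) gives
\begin{equation}\label{Ebound}
|E\cap A|\le C\delta^{-4}|B(r)\cap A^\lambda|\qquad(A\subset Q_{0.95}).
\end{equation}

The gradient of $w=(u+u^*)/2$ stays at distance at least $2\beta$ from $\partial\cN$, for a constant $\beta>0$. For $t\le0.9$ consider
$$v=\med\big(w-\beta\dist(\cdot,Q_t),\ u,\ w+\beta\dist(\cdot,Q_t)\big).$$
It has gradient in $\cN^\circ$ and equals $w$ on $Q_t$. It equals $u$ outside $E\cap Q_t^\lambda$, so it extends by $u$ to $Q_1$. On $B(r+3\delta)$ we have $|\nabla u-\nabla u^*|\ge\delta$. Proposition \ref{strictprop} and (4) therefore give
$$\ell^{10}\ge\int_{Q_1}\big(\ent(\nabla v)-\ent(\nabla u)\big)\ge\omega(\delta)\,|B(r+3\delta)\cap Q_t|-C|E\cap(\partial Q_t)^\lambda| .$$

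For $0\le j\le16$ put $t_j=0.9-j/100$ and $m_j=|B(\rho+3j\delta)\cap Q_{t_j}|$. Insert \eqref{Ebound} in the last inequality, and average over $t\in[t_{j+1},t_{j+1}+1/200]$. We find
$$m_{j+1}\le\omega(\delta)^{-1}\big(\ell^{10}+C\delta^{-4}\lambda\,m_j\big)\le\ell^9+\ell^{1/2}m_j .$$
Hence $m_{16}\le5\ell^8$. Every segment in $Q_{1/2}$ then has a translate, at distance at most $\ell^4$, that meets $B(\rho+48\delta)$ in length at most $5\ell^4$. Integrating $\nabla u$ along it shows that $u$ is $(\rho+48\delta,C\ell^4)$-flat on $Q_{1/2}$.
\end{proof}

\subsection{The local slope}

\begin{thm}\label{slopethm}
For every $\gamma>0$ there are $\varepsilon>0$ and $r_0$ with the following property. Let $R$ be large enough, and let $\psi$ be $\varepsilon$-planar around $Q_R$. Then for all $z\in\Lambda\cap Q_{R/2}$ and $r_0\le r\le\sqrt R$,
$$\PP_{Q_R,\psi}\Big(\max_{x\in Q_r(z)}|h(x)-h(z)-s\cdot(x-z)|>\gamma r\Big)\le\exp(-r^{1/10}).$$
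\end{thm}

\begin{proof}
We first check that $H_{Q_R,\psi}$ is $(0,C\varepsilon R)$-flat on $Q_R$. Take a uniform element of $\cT_n(s^{(n)})$ with $n=\lceil10R\rceil$. Normalize it at a point of $\Lambda$ outside $Q_R+n\Lambda$, and condition on its values outside this set. By \eqref{conct} and Jensen's inequality, we find a $\psi'$ such that $H_{Q_R,\psi'}$ is within $CR^{2/3}$ of a plane of slope $s$ on $Q_{2R}$. Up to a constant, $\psi$ and $\psi'$ differ by at most $2\varepsilon R$ on $\partial^*Q_R$. Monotonicity gives the claim.

For a square $Q=Q_t(z)\subset Q_R$, let $\mathcal G(Q)$ be the event that $|h-H_{Q,h}|\le t^{0.6}$ on $Q$. By \eqref{conc} it fails with probability at most $Ct^2\exp(-ct^{1/5})$. Put $\alpha=1/500$. On this event, for $\rho\le\rho_0$ and $t^{-\alpha}\le\ell\le c$,
\begin{equation}\label{step}
\begin{gathered}
\text{if $h$ is $(\rho,\ell t)$-flat on $Q_t(z)$,}\\
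\text{then $h$ is $(\rho+50\delta(\ell),\ell^2t/2)$-flat on $Q_{t/2}(z)$.}
\end{gathered}
\end{equation}
Indeed, apply Proposition \ref{varprop} in $Q$ with boundary values $h$. It gives a function $u$ within $2\ell^{10}t$ of $h$. Rescaled to $Q_1$, this function satisfies the hypotheses of Lemma \ref{flatlem} with $2\ell$ in place of $\ell$.

On $\mathcal G(Q_R)$, $h$ is $(0,\ell_0t_0)$-flat on $Q_{t_0}(z)$, with $t_0=R/2$ and $\ell_0=C\varepsilon$. We iterate \eqref{step} in two stages.

In the first stage we take $t_{j+1}=t_j/2$ and $\ell_{j+1}=\ell_j^2$, as long as $\ell_j\ge t_j^{-\alpha}$. This lasts $O(\log\log R)$ steps, so it ends with $t_j\ge2\sqrt R$. The total increase of $\rho$ is a geometric sum, at most $C\delta(\ell_0)$.

In the second stage we take $\ell_j=t_j^{-\alpha}$ and $t_{j+1}=t_j^{1-\alpha}$. The hypothesis of \eqref{step} propagates, because $t_j^{1-2\alpha}\le t_{j+1}^{1-\alpha}$. We apply \eqref{step} as long as $t_j\ge2r$. Since $\log t_j$ is a geometric sequence, the total increase of $\rho$ is at most $C(\log r)^{-1/30}$.

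For $\varepsilon$ small and $r_0$ large, $\rho$ stays below $\min(\rho_0,\gamma/4)$ throughout. The last step shows that $h$ is $(\gamma/4,(2r)^{1-\alpha})$-flat on $Q_r(z)$, which gives the required bound on the maximum. The events used fail with total probability at most $\exp(-r^{1/10})$.
\end{proof}

\subsection{Towers and height fluctuations}

Let $\dep(x)$ be the length of the longest path from $x$ along which $h$ decreases. Such a path ends at a vertex $y$ with $h(y)=h(x)-d(x,y)$. Since $s\in\cN^\circ$, Theorem \ref{slopethm} with $\gamma$ small makes long paths unlikely. There is thus an $\varepsilon_0>0$ such that, for large $R$ and $\varepsilon_0$-planar $\psi$,
\begin{equation}\label{tail}
\PP_{Q_R,\psi}(\dep(x)\ge t)\le C\exp(-ct^{1/10})\qquad(x\in Q_{R/3},\ t\le R^{1/3}).
\end{equation}

\begin{prop}\label{MWprop}
Under these assumptions, for all $k\in\Z$ and $1\le r\le R^{1/10}$,
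$$\PP_{Q_R,\psi}\big(h(0)=k,\ \dep(0)\le r\big)\le\frac{Cr^2}{\sqrt{\log R}} .$$
In particular $\max_k\PP_{Q_R,\psi}(h(0)=k)\to0$ as $R\to\infty$, uniformly in $\psi$.
\end{prop}

\begin{proof}
Put $m=R^{1/3}$. Sums over towers are now restricted to those contained in $Q_R$ with at most $m$ vertices. Let
$$\xi_T=\kappa_T\,(\one_{T\ {\rm raisable}}-\one_{T\ {\rm lowerable}}).$$
The bijection $h\mapsto h+2\cdot\one_T$ gives, for any observable $G$, the summation by parts formula
\begin{equation}\label{ibp}
\E[\xi_TG]=-\kappa_T\,\E\big[\one_{T\ {\rm raisable}}\,\big(G(h+2\cdot\one_T)-G(h)\big)\big].
\end{equation}
In particular $a_{T,T'}=\E[\xi_T\xi_{T'}]$ vanishes unless $T$ and $T'$ meet or are adjacent.

Let $f$ equal $1$ on $Q_{\sqrt m}$, vanish outside $Q_m$, and be an affine function of $\log|x|_\infty$ in between. Then $\sum_{x\sim y}(f(x)-f(y))^2\le C/\log m$. Let $f_T$ be the value of $f$ at the first vertex of $T$, and set
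$$X=\sum_Tf_T\,\xi_T,\qquad Y=\sum_T\xi_T .$$
By symmetry of $a_{T,T'}$,
\begin{equation}\label{square}
\E X^2=\sum_Tf_T^2\,\E[\xi_TY]-\frac12\sum_{T,T'}(f_T-f_{T'})^2a_{T,T'} .
\end{equation}

Consider the first sum. Write $Y=\sum_xY_x$, where $Y_x$ is the left side of \eqref{towerid} with our restriction on towers. Suppose that $\dep\le m/3$ on $Q_{C_0m}$, for a large constant $C_0$. Let $T$ be raisable with $f_T\ne0$, and let $\tilde h=h+2\cdot\one_T$.

A descending path of $\tilde h$ cannot enter $T$ from outside. It consists of a piece of $T$ followed by a descending path of $h$, either of which may be empty. So for $x$ within distance $2m$ of $T$, the restriction on towers has no effect, and $Y_x=\sum_{y\sim x}J(x,y)$ for both $h$ and $\tilde h$. For other $x$, neither side of this equation changes when $T$ is raised. By antisymmetry of $J$,
$$Y(\tilde h)-Y(h)=\sum_x\sum_{y\sim x}\big(J_{\tilde h}(x,y)-J_h(x,y)\big)=0 .$$
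Without the assumption on $\dep$, there are at most $Cm^2$ raisable towers with $f_T\ne0$, and each changes $Y$ by at most $Cm^2$. By \eqref{ibp} and \eqref{tail}, the first sum in \eqref{square} is at most $Cm^6\exp(-cm^{1/10})$.

For the second sum, put $\tau_x=1+\min(\dep(x),m)$. At most $C\tau_x^2$ towers starting at $x$ have $\xi_T\ne0$, since a lowerable tower is determined by its last vertex. Two such towers, starting at $x$ and $y$, can touch only if $d(x,y)\le\tau_x+\tau_y$. When $f(x)\ne f(y)$, the sum of $|a_{T,T'}|$ over towers starting at $x$ and $y$ is therefore at most
$$C\,\E\big[\tau_x^2\tau_y^2\,\one_{\tau_x+\tau_y\ge d(x,y)}\big]\le C\,d(x,y)^{-10},$$
by \eqref{tail}. We bound $(f(x)-f(y))^2$ by the Cauchy--Schwarz inequality along a geodesic. The second sum is then at most $C\sum_{x\sim y}(f(x)-f(y))^2$ in absolute value. We conclude that
$$\E X^2\le C/\log R .$$

Now take $x\in Q_{\sqrt m}$ and $G=\one_{h(x)>j}$ in \eqref{ibp}. All the terms of $-\E[XG]$ are nonnegative. Keeping only the tower $T=(x)$, we get
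$$\PP(x\text{ is a local minimum},\ h(x)=j)\le-\E[XG]\le C/\sqrt{\log R}.$$
If $h(0)=k$ and $\dep(0)\le r$, some local minimum $x$ has $d(0,x)\le r$ and $h(x)=k-d(0,x)$. Summing over $x$ proves the bound. The last assertion follows from \eqref{tail}.
\end{proof}

\subsection{Local statistics I: translation invariance}

We use a swap along a disagreement cluster, as in \cite{vdB,She,CPST}.

\begin{lemma}\label{translem}
Fix a finite $W\subset\G$ and $v\in\Lambda$. Under $\PP_{Q_R,\psi}$, the total variation distance between the laws of $(h(x)-h(0))_{x\in W}$ and $(h(x+v)-h(v))_{x\in W}$ tends to $0$ as $R\to\infty$, uniformly over $\varepsilon_0$-planar $\psi$.
\end{lemma}

\begin{proof}
We may assume that $W$ is connected and contains $0$. Let $h,\tilde h$ be independent samples, and put $g(x)=\tilde h(x+v)+d(0,v)$. Then $g\ge h$ outside $D=Q_R\cap(Q_R-v)$. Indeed, for $x\notin D$ the functions $h$ and $\tilde h$ agree at $x$ or at $x+v$.

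Let $\mathcal S$ be the event that $W$ lies in a component of $\{h\ne g\}$ contained in $D$. Exchanging $h$ and $g$ on this component is a measure preserving involution of $\mathcal S$. So the laws of $h$ and $g$ on $W$ are at distance at most $1-\PP(\mathcal S)$.

The difference $h-g$ is even and changes by at most $2$ along an edge, so it has a constant sign on each component. The positive components lie in $D$, and the involution reverses the sign. Hence, for a constant $C_{W,v}$,
$$\PP(\mathcal S)=2\,\PP(h>g\text{ on }W)\ge2\,\PP\big(h(0)-\tilde h(0)>C_{W,v}\big).$$
By symmetry the right side equals $1-\PP(|h(0)-\tilde h(0)|\le C_{W,v})$. It tends to $1$ by Proposition \ref{MWprop}.
\end{proof}

\subsection{Local statistics II: convergence to the pure phase}

\begin{thm}\label{mainthm}
Consider the uniform 6V or 20V model. Let $s\in\cN^\circ$, let $W\subset\G$ be finite, and let $\gamma>0$. There are $\varepsilon>0$ and $R_0$ such that, for all $R\ge R_0$ and all $\psi$ that are $\varepsilon$-planar around $Q_R$ with slope $s$, the laws of $(h(x)-h(0))_{x\in W}$ under $\PP_{Q_R,\psi}$ and under $\mu_s$ are at total variation distance at most $\gamma$.
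\end{thm}

\begin{proof}
Take any $R_n\to\infty$, $\varepsilon_n\to0$, and $\psi_n$ that is $\varepsilon_n$-planar around $Q_{R_n}$. By compactness, it is enough to show that every local limit $\nu$ of the laws of $h-h(0)$ equals $\mu_s$.

Such a limit is a Gibbs measure, and it is $\Lambda$-invariant by Lemma \ref{translem}. Theorem \ref{slopethm} passes to the limit for each value of its parameter $\gamma$. By the Borel--Cantelli lemma, $h(x)=s\cdot x+o(|x|)$ holds $\nu$-almost surely. So almost every ergodic component of $\nu$ has slope $s$, and $\nu=\mu_s$ by Theorem \ref{shethm}.
\end{proof}

We now turn to arbitrary domains. Let $D_N\subset\G$ be finite. Let $h_N$ be uniform among the height functions of the graph $D_N\cup\partial^*D_N$ with prescribed values on $\partial^*D_N$. Let $\mathcal U\subset\R^2$ be open, with $N\mathcal U\cap\G\subset D_N$. We say that $\mathfrak h$ is the \emph{limit shape} on $\mathcal U$ if
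\begin{equation}\label{shape}
\max_{x\in N\mathcal U\cap\G}\big|N^{-1}h_N(x)-\mathfrak h(x/N)\big|\longrightarrow0\qquad\text{in probability}.
\end{equation}
For domains of diameter $O(N)$, concentration and the Arzel\`a--Ascoli theorem give \eqref{shape} along subsequences, after a vertical shift. For convergent domains and boundary values, the variational principle identifies $\mathfrak h$ as the maximizer of the entropy \cite{She,LT,DS}.

A point $x_0\in\mathcal U$ is \emph{liquid} if $\mathfrak h$ is differentiable at $x_0$ and $\nabla\mathfrak h(x_0)\in\cN^\circ$. By Rademacher's theorem, almost every point is liquid or has a frozen slope.

\begin{thm}\label{shapethm}
Consider the uniform 6V or 20V model, and assume \eqref{shape}. Let $x_0$ be a liquid point, and let $z_N\in\Lambda$ be any sequence with $z_N/N\to x_0$. Then $h_N(z_N+\cdot)-h_N(z_N)$ converges locally in distribution to $\mu_{\nabla\mathfrak h(x_0)}$.
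\end{thm}

\begin{proof}
Fix $W$ and $\gamma$, and take $\varepsilon$ from Theorem \ref{mainthm} with $s=\nabla\mathfrak h(x_0)$. Choose $t>0$ so small that $Q_{2t}(x_0)$ is well inside $\mathcal U$, and $\mathfrak h$ is within $\varepsilon t/2$ of its tangent plane there. Put $R=tN$.

Geodesics between points of $Q_{R+C}(z_N)$ stay in $D_N$, so the restriction of $h_N$ to this square is a pattern. Given $h_N$ outside $Q_R(z_N)$, its law inside is therefore a translate of some $\PP_{Q_R,\psi}$. By \eqref{shape}, $\psi$ is $\varepsilon$-planar with probability tending to $1$. Theorem \ref{mainthm} concludes the proof.
\end{proof}

\section{Examples}\label{exsec}

\subsection{Example I: Alternating Sign Matrices}

In the usual coordinates of the square lattice, $\cN=[-1,1]^2$. An ASM $A$ of size $N$ corresponds to the height function
$$h(i,j)=i+j-2\sum_{a\le i,\ b\le j}A_{ab}\qquad(0\le i,j\le N).$$
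The entry $A_{ij}$ is $-1/2$ times the mixed difference of $h$. The same formula defines a random infinite array under $\mu_s$. By uniqueness in Theorem \ref{shethm}, its law is invariant under all translations, including the odd ones.

The limit shape $\mathfrak h$ is given explicitly in \cite[Theorem 1.1]{BO}. The midlines of the square cut the interior of the arctic curve into four open quarters. In each of them $\mathfrak h$ is a nondegenerate critical value of an analytic family \cite[Theorem 5.6]{BO}, and is thus real analytic. It is not affine there, as its values on the arctic curve and on the midlines show. By the diagonal symmetry, neither partial derivative is constant. So within each quarter the slope is frozen at most on a closed set of measure zero.

\begin{cor}
Let $A$ be a uniform ASM of size $N$, and let $(i_N,j_N)/N$ tend to a liquid point $x_0$. Then the array $(A_{i_N+a,\,j_N+b})_{a,b}$ converges locally in distribution to the array of $\mu_{\nabla\mathfrak h(x_0)}$. The liquid points include an open subset of full measure of the interior of the arctic curve.
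\end{cor}

In particular the probabilities that the single entry $A_{i_Nj_N}$ equals $1$, $0$ or $-1$ converge.

\subsection{Example II: The 20V model on a triangle}

The boundary conditions of \cite{DF} fix the orientation of all external edges of a triangle, and hence the heights around it. At the combinatorial point of that paper, all twenty weights equal $1$. Theorem \ref{shapethm} thus describes the liquid phase of its phase diagram. Near each liquid point $x_0$, the joint law of any finite set of vertex configurations converges to that under $\mu_{\nabla\mathfrak h(x_0)}$. The same holds on the square of \cite{DDG}. The two geometries have identical local limits at points where their limit shapes have the same non-frozen gradient.

\subsection{Example III: Infinite volume}

Theorem \ref{mainthm} also removes the assumption of translation invariance from Theorem \ref{shethm}. For instance, no Gibbs measure consists of a pure phase with an extra step pinned along a line.

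\begin{cor}
Let $s\in\cN^\circ$. If $\nu$ is a Gibbs measure under which $h(x)-h(0)=s\cdot x+o(|x|)$ almost surely, then $\nu=\mu_s$.
\end{cor}

\begin{proof}
For every $\varepsilon$, the sample is $\varepsilon$-planar around $Q_R$ with probability tending to $1$ as $R\to\infty$. Condition on it outside $Q_R$ and apply Theorem \ref{mainthm}.
\end{proof}

\section{Discussion/conclusion}\label{discsec}

We have shown that in the uniform 6V and 20V models, the local behaviour at a liquid point depends on the domain and on the boundary conditions only through the slope of the limit shape. No formula for the entropy was needed, nor any bound on its second derivatives.

The results are limited to uniform weights. We expect the counting arguments to extend to 6V weights with $c\ge\max(a,b)$, where monotonicity persists. Lemma \ref{towerlem} would have to be replaced, and the replacement must fail to give fluctuations in the antiferroelectric phase, where the height is localized. It would be interesting to derive such an identity from the Yang--Baxter equation, for all the integrable weights of \cite{DF}.

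We have not proved that limit shapes are differentiable at every point inside the arctic curve. We also have no rate of convergence to $\mu_s$, because the last step uses compactness. Finally, \eqref{ibp} and \eqref{square} resemble the integration by parts formula of a Gaussian free field. They may be a starting point for the study of height fluctuations across the whole liquid region.

\end{document}
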